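\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\A}{\mathbf A}
\newcommand{\bb}{\mathbf b}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
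\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\wt}{wt}

\title[The monodromy of the Casimir connection is faithful]{The monodromy of the Casimir connection\\ is faithful}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the monodromy of the Casimir connection of a symmetrisable Kac--Moody algebra is faithful on the sum of its integrable highest weight modules. Equivalently, the quantum Weyl group operators satisfy no relations other than the braid relations. The proof computes the leading term of the image of a Chevalley generator under an arbitrary braid, in terms of a complex of modules over a preprojective algebra. It follows that the pure Artin group of every Coxeter system of finite rank is residually torsion--free nilpotent. We also show that the affine braid group acts faithfully on the finite--dimensional representations of the quantum loop algebra, and deduce that affine Artin groups are residually finite.
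\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $\g$ be a complex semisimple Lie algebra with Weyl group $W$. The Casimir connection
\[
\nabla_C=d-\hbar\sum_{\alpha\in\Phi^+}\frac{d\alpha}{\alpha}\,\kappa_\alpha
\]
was found by De Concini, Millson--Toledano Laredo \cite{MTL} and Felder--Markov--Tarasov--Varchenko \cite{FMTV}. It lives on the regular part of a Cartan subalgebra, and its residues $\kappa_\alpha$ are the truncated Casimir operators of the root subalgebras. Its monodromy is an action of the braid group $B_W$. Toledano Laredo proved that this action is given by Lusztig's quantum Weyl group operators \cite{TL1}, and Appel--Toledano Laredo extended the theorem to symmetrisable Kac--Moody algebras \cite{ATL}. The trigonometric Casimir connection \cite{TL2} and the elliptic one of Toledano Laredo--Yang \cite{TLY} were introduced together with conjectures of the same kind.

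Such statements identify two representations of a braid group, but leave their kernel undetermined. In this paper we show that, for every symmetrisable Kac--Moody algebra, the kernel is trivial.

\subsection{Faithfulness}

From now on, $\g$ is a symmetrisable Kac--Moody algebra. The monodromy of its Casimir connection means the $W$--equivariant monodromy constructed in \cite{ATL}, with $\hbar$ a formal variable.

\begin{thm}[Theorem \ref{th:faithful}]\label{th:A}\hfill
\begin{enumerate}
\item The quantum Weyl group action of $B_W$ on the direct sum of the integrable highest weight $U_q\g$--modules is faithful.
\item The monodromy of the Casimir connection on the direct sum of the integrable highest weight $\g$--modules is a faithful representation of $B_W$.
\end{enumerate}
\end{thm}

\subsection{Pure Artin groups}

Let $(W,S)$ be any Coxeter system with $S$ finite, $B_W$ its Artin group, and $P_W$ the kernel of $B_W\to W$. Up to signs, pure braids act trivially in the classical limit. Combining this with Theorem \ref{th:A} and an unfolding of the Coxeter graph gives the following result, in which $W$ need not be crystallographic.

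\begin{thm}[\S\ref{ss:pure}]\label{th:B}
The pure Artin group $P_W$ is residually torsion--free nilpotent. In particular, it is bi--orderable.
\end{thm}

\subsection{Quantum loop algebras}

Let $\dot\g$ be a finite--dimensional simple Lie algebra. The affine braid group acts on finite--dimensional representations of the quantum loop algebra $U_\hbar(L\dot\g)$. This is the action which appears in the trigonometric monodromy conjecture of \cite{TL2}.

\begin{thm}[\S\ref{ss:loop}]\label{th:C}\hfill
\begin{enumerate}
\item The affine braid group acts faithfully on the direct sum of the finite--dimensional representations of $U_\hbar(L\dot\g)$.
\item Every Artin group of affine type is residually finite.
\end{enumerate}
\end{thm}

\subsection{Leading terms}

These results rest on one computation, which we state here for a symmetric Cartan matrix. The group $B_W$ acts on $U_q\g$ by Lusztig's automorphisms $T_g$, and on complexes of modules over a preprojective algebra by spherical twists. Let $L_j$ be the simple module at the vertex $j$. Each cohomology module $H^l(gL_j)$ is rigid, and so labels an element $G_l$ of the dual canonical basis. After rescaling the generators, one may set $q=1$ and $K_i=1$ in $T_g(E_j)$. The result lies in a graded commutative domain $\cO\otimes\cO$, whose two factors come from $U^-_q\g$ and $U^+_q\g$.

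\begin{thm}[Proposition \ref{pr:crystal}, Theorem \ref{th:leading}]\label{th:D}
For every $g\in B_W$, the top degree part of this specialisation of $T_g(E_j)$ is
\[
\prod_{l\text{ odd}}G_l\ \otimes\prod_{l\text{ even}}G_l .
\]
In particular, its degree is the total dimension of $H^\bullet(gL_j)$.
\end{thm}

Thus, in contrast with the passage to a Grothendieck group, the passage from complexes to the quantum group produces no cancellation between cohomological degrees. To obtain Theorem \ref{th:A}, we add a vertex $o$ to the Dynkin diagram and use the fact that no non--trivial braid fixes $L_o$.

\subsection{Relation to earlier work}

When $W$ is finite, faithful linear representations of $B_W$ were found by Bigelow, Krammer, Cohen--Wales and Digne \cite{Bi,Kr,CW,Di}. Theorem \ref{th:B} is due to Falk--Randell for the symmetric group \cite{FR}, and to Marin for all finite $W$ \cite{Ma}. To our knowledge, Theorems \ref{th:A} and \ref{th:B} were not known for general infinite $W$. Nor was residual finiteness known in the affine types $\widetilde E_n$ and $\widetilde F_4$.

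Faithfulness of the action by spherical twists was proved in Dynkin type by Brav--Thomas \cite{BT}. The general statement that we need is Theorem \ref{th:detect}. Its proof follows the strategy of OpenAI's recent solution of the $K(\pi,1)$ conjecture \cite{O}. The framing vertex, the harmonic extension of cohomology over spherical cosets, and the convex hulls of subquotients all come from there. We do not count Theorem \ref{th:detect} among the main novelties of this paper. We include a proof because we know no reference for it in this form, and because we need only connectivity, which allows a short argument.

We also use the bosonic extension of Kashiwara--Kim--Oh--Park and its braid symmetries \cite{KKOP1,KKOP2}, and the braid operators on extended crystals introduced by Park in finite type \cite{Pa}. The braid group action on the classical limit of $U_q\g$ goes back to De Concini--Kac--Procesi \cite{DKP}, and was related to the Casimir connection by Boalch \cite{Bo}.

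\subsection{Scope}

We do not treat the elliptic braid group of \cite{TLY}, which is not given as an Artin group. Theorems \ref{th:A} and \ref{th:C} concern all modules at once, so they do not imply linearity. Since $P_W$ has infinite index when $W$ is infinite, Theorem \ref{th:B} does not by itself imply that $B_W$ is residually finite.

\section{Artin groups and spherical twists}\label{se:twists}

In this section, we let an arbitrary Artin group act on the derived category of a preprojective algebra.

\subsection{Unfoldings}\label{ss:unfold}

Let $(W,S)$ be a Coxeter system with $S$ finite and Coxeter matrix $(m_{st})$. Denote the generators of $B_W$ by $\sigma_s$, and the positive lift of $w\in W$ by $\sigma_w$. For $J\subset S$, let $W_J$ and $B_J$ be the parabolic subgroups, and $B_J^+$ the Artin monoid. The set $J$ is \emph{spherical} if $W_J$ is finite. In that case every element of $B_J$ has the form $\beta_1^{-1}\beta_2$ with $\beta_i\in B_J^+$, and any two elements of $B_J^+$ have a least common right multiple \cite{BS}.

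\begin{definition}
An \emph{unfolding} of $W$ consists of the following data.
\begin{itemize}
\item A finite graph with vertex set $I=\bigsqcup_{s\in S}I_s$, where each $I_s$ is non--empty and contains no edge. We write $n_{aa'}$ for the number of edges between $a$ and $a'$.
\item Positive real numbers $\omega_a$, $a\in I$, such that
\[
\sum_{a\in I_s}n_{aa'}\,\omega_a=c_{st}\,\omega_{a'}\qquad(s\ne t,\ a'\in I_t).
\]
Here $c_{st}=c_{ts}$ equals $2\cos(\pi/m_{st})$ if $m_{st}<\infty$, and is at least $2$ otherwise.
\end{itemize}
\end{definition}

Every $W$ has an unfolding (cf.\ \cite{Cr,HL}). Let $\Sigma$ be the product of the sets $\{1,\dots,m_e-1\}$ over the pairs $e=\{s,t\}$ with $3\le m_e<\infty$. Put $I_s=\{s\}\times\Sigma$ and $\omega_{(s,j)}=\prod_e\sin(\pi j_e/m_e)$. If $3\le m_{st}<\infty$, join $(s,j)$ to $(t,j')$ when $j$ and $j'$ differ by $\pm1$ at $\{s,t\}$ and agree elsewhere. If $m_{st}=\infty$, join $(s,j)$ to $(t,j)$ by two edges.

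Let $\widetilde W$ be the Weyl group of the symmetric Cartan matrix of the graph $I$. By Perron--Frobenius theory, the subgraph $I_J=\bigcup_{s\in J}I_s$ is a union of ADE diagrams whenever $J$ is spherical. For $J=\{s,t\}$, all of these have Coxeter number $m_{st}$. The two alternating products of length $m_{st}$ in $\prod_{a\in I_s}\sigma_a$ and $\prod_{a\in I_t}\sigma_a$ are then both equal to the lift of the longest element. Hence $\sigma_s\mapsto\prod_{a\in I_s}\sigma_a$ defines homomorphisms $B_W\to B_{\widetilde W}$ and $W\to\widetilde W$.

\subsection{The preprojective algebra}

Fix an unfolding, and add a vertex $o$ joined by two edges to every $a\in I$. Let $\Pi$ be the completed preprojective algebra of this connected, non--Dynkin graph. Let $\cH$ be the category of finite length $\Pi$--modules, $L_a$ its simple objects, and $\cD=D^b(\cH)$. Write $\cH_J\subset\cH$ for the modules supported on $I_J$. We use the following facts \cite{BIRS,BKT}.

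\begin{itemize}
\item $\Hom(X,Y)\cong\Hom(Y,X[2])^*$ in $\cD$. The Euler form $\chi$ is the symmetric Cartan form on dimension vectors. For modules,
\begin{equation}\label{eq:chi}
\chi(M,N)=\dim\Hom(M,N)-\dim\Ext^1(M,N)+\dim\Hom(N,M).
\end{equation}
\item For $a\in I$, derived tensor product with the ideal $\Pi(1-e_a)\Pi$ is an autoequivalence $\Theta_a$ with $\Theta_aL_a=L_a[1]$. There is a natural triangle
\begin{equation}\label{eq:twist}
\Hom^\bullet(L_a,X)\otimes L_a\to X\to\Theta_a^{-1}X .
\end{equation}
In particular, $\Theta_a$ does not change the cohomology of $X$ at the vertices other than $a$.
\item The $\Theta_a$ satisfy the braid relations of $\widetilde W$. Their composition along a reduced word is given by a tilting module of projective dimension at most one. It maps $\cH$ into $\cD^{[-1,0]}$, and its inverse maps $\cH$ into $\cD^{[0,1]}$.
\end{itemize}

Thus $B_W$ acts on $\cD$ up to isomorphism of functors, with $\sigma_s$ acting by $\Theta_s=\prod_{a\in I_s}\Theta_a$. We write $\Theta_w$ for the action of $\sigma_w$.

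\begin{theorem}\label{th:detect}
If $g\in B_W$ and $gL_o\cong L_o$, then $g=1$. In particular, $B_W\to B_{\widetilde W}$ is injective.
\end{theorem}

The proof occupies Section \ref{se:proof}.

\subsection{Weighted dimension vectors}

Let $V$ be the real vector space with basis $\gamma_s$, $s\in S\sqcup\{o\}$, ordered coordinatewise. For $s,t\in S$ distinct, set
\[
(\gamma_s,\gamma_s)=2,\qquad(\gamma_t,\gamma_s)=-c_{st},\qquad(\gamma_o,\gamma_s)=-2\sum_{a\in I_s}\omega_a .
\]
The group $W$ acts on $V$ by the reflections $v\mapsto v-(v,\gamma_s)\gamma_s$. Define an additive map $d$ from objects of $\cD$ to $V$ by $d(L_a)=\omega_a\gamma_s$ for $a\in I_s$, and $d(L_o)=\gamma_o$. The definition of an unfolding gives
\begin{equation}\label{eq:fold}
(d(X),\gamma_s)=\sum_{a\in I_s}\omega_a\,\chi(X,L_a)\qquad\text{and}\qquad d(\Theta_sX)=s\,d(X).
\end{equation}

Let $J$ be spherical and $w\in W_J$. If $s\in J$ and $\ell(ws)>\ell(w)$, then $d(\Theta_wL_a)=\omega_aw\gamma_s\ge0$ for $a\in I_s$. So the root $[\Theta_wL_a]$ is positive, and reduced words in $W_J$ unfold to reduced words in $\widetilde W$. Set
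\[
\cF_w=\{N\in\cH\mid\Theta_w^{-1}N\in\cH[-1]\}.
\]

\begin{lemma}\label{le:tilt}
Let $J$ be spherical and $w\in W_J$.
\begin{enumerate}
\item For any module $M$, and any submodule $K\subset M$ lying in $\cH_J$, one has $d(H^0\Theta_wM)\ge w\,d(M/K)$. Equality holds for some $K$.
\item $\cF_w$ lies in $\cH_J$ and is closed under submodules. If $X\in\cD^{\le k}$, then $\Theta_w^{-1}X\in\cD^{\le k}$ if and only if $\Hom(H^kX,\cF_w)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hearts $\Theta_w^{\pm1}\cH$ are tilts of $\cH$. Hence $M$ has a submodule $K$ with $\Theta_wK\in\cH[1]$ and $\Theta_w(M/K)\in\cH$. Likewise, $\cF_w$ is a torsion--free class whose torsion class is $\cH\cap\Theta_w\cH$. Both $K$ and $\cF_w$ lie in $\cH_J$, because $\Theta_w$ does not change cohomology outside $I_J$. This gives (2), and the case of equality in (1). For arbitrary $K$, we have $w\,d(M/K)\le d(H^0\Theta_w(M/K))\le d(H^0\Theta_wM)$, since $H^0\Theta_w$ is right exact.
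\end{proof}

Note that $\cF_s$ consists of the direct sums of the $L_a$ with $a\in I_s$.

\section{Proof of Theorem \ref{th:detect}}\label{se:proof}

In this section, we assign heights to spherical cosets and show that the peaks of a path can always be removed.

\subsection{Heights}

Let $J$ be spherical, and let $V_J$ be the span of the $\gamma_s$ with $s\in J$. The form is positive definite on $V_J$, and the dual basis $\varpi_s\in V_J$ satisfies $\varpi_s\ge0$. For $v\in V$, let $v^J$ be the unique vector in $v+V_J$ orthogonal to $V_J$. It is a linear function, with non--negative coefficients, of the coordinates of $v$ outside $J$.

Set $X_g=gL_o$, and fix $k\ge0$. Call $g\in B_W$ \emph{admissible} if $X_g\in\cD^{\le k}$. In that case, put $M_g=H^k(X_g)$ and $d(g)=d(M_g)$. If $g$ is admissible, so is $\beta g$ for every positive $\beta$, and $M_{\sigma_wg}=H^0\Theta_wM_g$.

A \emph{cell} of type $J$ is a coset $\lambda=B_Jg$ with $J$ spherical and $g$ admissible. The vector $p(\lambda)=d(g)^J$ does not depend on the admissible representative $g$. The \emph{height} of $\lambda$ is $\sum_{s\in S}p(\lambda)_s$. Heights lie in a finitely generated semigroup of non--negative reals, so only finitely many of them lie below any given bound.

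Let $\cX_k$ be the graph whose vertices are the cells, with an edge between $\lambda'=B_{J\setminus s}\,g$ and $\lambda=B_Jg$ for each $s\in J$ and admissible $g$. Along such an edge, $p(\lambda')-p(\lambda)$ is a multiple of $\varpi_s$. This multiple has the same sign as $d(g)_s-p(\lambda)_s$, and as $(p(\lambda'),\gamma_s)$. In particular, adjacent cells of equal height have the same vector $p$. Let $\cX_k^{<c}$ be the full subgraph on the cells of height less than $c$.

\begin{prop}\label{pr:peak}
Let $c>0$. If two vertices of $\cX_k^{<c}$ are joined by a path of height at most $c$, then they are joined in $\cX_k^{<c}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:detect}]
The cosets $\{1\}$ and $\{g\}$ are joined by a path in $\cX_k$ for some large $k$, and both have height zero. By Proposition \ref{pr:peak}, the path can be taken to have height zero.

Suppose $k\ge1$. A cell $B_Jh$ has height zero exactly when $M_h\in\cH_J$. In that case $M_{\sigma_wh}=0$ for the longest element $w\in W_J$, by Lemma \ref{le:tilt}(1). So the cells of height zero form the graph $\cX_{k-1}$. By induction, there is a path of height zero in $\cX_0$.

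For $k=0$ we have $p(\lambda)_o=1$. Since $(\gamma_o,\gamma_s)<0$, this forces $p(\lambda)_s>0$ for every $s$ in the type of $\lambda$. Cells of height zero therefore have empty type, and no two of them are adjacent. Hence $g=1$.
\end{proof}

The rest of this section proves Proposition \ref{pr:peak}, with $k$ fixed.

\begin{lemma}\label{le:chain}
Two cells $B_{J'}g\subset B_Jg$ with $J'\subset J$ are joined by a path whose height is at most the larger of their heights.
\end{lemma}

\begin{proof}
Take $g$ admissible, and enlarge $R=J'$ to $J$ one element at a time. As long as possible, add an element $s$ with $(d(g)^R,\gamma_s)\ge0$. This does not increase the height. When no such $s$ is left, $(d(g)^R,\gamma_s)\le0$ for all $s\in J$. Each further step adds to $d(g)^R$ a non--negative vector supported on the new type, and so preserves these inequalities. From then on, the height does not decrease.
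\end{proof}

\subsection{Descents}

Fix a cell $\lambda$ of type $J$ and height $c$, and set $p=p(\lambda)$. A \emph{descent} of $\lambda$ is a pair $(h,s)$, where $h\in\lambda$ is admissible, $s\in J$ and $d(h)_s<p_s$. It determines a cell $B_{J\setminus s}\,h$ of height less than $c$.

\begin{prop}\label{pr:descent}
The cells of all descents of $\lambda$ lie in one component of $\cX_k^{<c}$.
\end{prop}

We need two lemmas.

\begin{lemma}\label{le:above}
If $h_1,h_2\in\lambda$ are admissible, there is an admissible $h_0$ with $h_1,h_2\in B_J^+h_0$.
\end{lemma}

\begin{proof}
Choose $\beta_1,\beta_2\in B_J^+$ with $\beta_1h_1=\beta_2h_2$, and call this element $h$. Let $\beta_0$ be the least common right multiple of $\beta_1$ and $\beta_2$. Let $U$ be the finite set of left divisors $\beta$ of $\beta_0$ such that $\beta^{-1}h$ is admissible. It contains $\beta_1,\beta_2$ and is closed under left divisors.

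Suppose that $\beta\sigma_s,\beta\sigma_t\in U$. By Lemma \ref{le:tilt}(2), $M_{\beta^{-1}h}$ has no non--zero quotient in $\cH_{\{s,t\}}$. The same lemma then shows that $\beta\sigma_w\in U$, where $w$ is the longest element of $W_{\{s,t\}}$. By the diamond lemma, $U$ has a greatest element, which must be $\beta_0$. Take $h_0=\beta_0^{-1}h$.
\end{proof}

For a module $M$, define a polytope in $V_J$ by
\[
\cP_J(M)=\operatorname{conv}\{d(M/K)-d(M)^J\mid K\subset M,\ K\in\cH_J\}.
\]
For $h\in\lambda$ admissible, let $\psi_h(y)=\max_{v\in\cP_J(M_h)}(v,y)$ be its support function. By Lemma \ref{le:tilt}(1), $\psi_h$ is linear on each Weyl chamber of $V_J$, and
\begin{equation}\label{eq:psi}
\psi_h(w^{-1}\varpi_s)=d(\sigma_wh)_s-p_s\qquad(w\in W_J,\ s\in J).
\end{equation}
Call $h$ \emph{unstable} if $0\notin\cP_J(M_h)$, that is, if $\psi_h$ takes a negative value.

We attach to an unstable $h$ a component $C(h)$ of $\cX_k^{<c}$. Let $\psi_h(y)<0$, and choose $w\in W_J$ such that $wy=\sum y_s\varpi_s$ with all $y_s\ge0$. By \eqref{eq:psi}, there is an $s$ with $y_s>0$ such that $(\sigma_wh,s)$ is a descent. Take the component which contains its cell. This component does not depend on the choices.
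\begin{itemize}
\item The cells of two descents $(h',s)$ and $(h',s')$ are both adjacent to $B_{J\setminus\{s,s'\}}h'$, whose height is less than $c$. So the choice of $s$ does not matter.
\item Another choice of $w$ changes $\sigma_w$ on the left by an element of $B_{J_0}$, where $J_0=\{t\mid y_t=0\}$. Since $s\notin J_0$, the cell is unchanged.
\item If $y'$ is close to $y$, any $w$ which serves for $y'$ serves for $y$, and the same $s$ can be used for both. Since the set $\{\psi_h<0\}$ is convex, the choice of $y$ does not matter.
\end{itemize}
If $(h,s)$ is a descent, then $h$ is unstable and $C(h)$ contains its cell.

\begin{lemma}\label{le:up}
Let $h=\sigma_sh'$, where $s\in J$ and $h'\in\lambda$ is admissible. If $h$ is unstable, then so is $h'$, and $C(h')=C(h)$.
\end{lemma}

\begin{proof}
Let $M=M_h$. By Lemma \ref{le:tilt}(2), $\Hom(M,L_a)=0$ for all $a\in I_s$. Let $z\neq0$ be the point of $\cP_J(M)$ closest to the origin. We claim that $(z,\gamma_s)\le0$.

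Suppose not. Then some $v=d(M/K)-p$ satisfies $(v,z)=(z,z)$ and $(v,\gamma_s)>0$. By \eqref{eq:fold} and \eqref{eq:chi}, some $L_a$ with $a\in I_s$ embeds in $M/K$. So $v-\omega_a\gamma_s$ lies in $\cP_J(M)$, and its product with $z$ is less than $(z,z)$. This contradicts the choice of $z$.

Put $y=-z$. Then $\psi_h(y)<0$ and $(y,\gamma_s)\ge0$. We may therefore choose $w$ with $wy$ dominant and $\ell(ws)>\ell(w)$. Then $\sigma_{ws}h'=\sigma_wh$, so $\psi_{h'}(sy)=\psi_h(y)<0$ by \eqref{eq:psi}. The pairs $(h',sy)$ and $(h,y)$ give the same descent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:descent}]
Given descents $(h_1,s_1)$ and $(h_2,s_2)$, take $h_0$ as in Lemma \ref{le:above}. By Lemma \ref{le:up}, $C(h_1)=C(h_0)=C(h_2)$.
\end{proof}

\subsection{Cells of equal height}

\begin{prop}\label{pr:plateau}
Let $\lambda'\subset\lambda$ be cells of types $J'\subset J$ with $p(\lambda')=p(\lambda)$. If $\lambda$ has a descent, then so does $\lambda'$.
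\end{prop}

Again we need two lemmas.

\begin{lemma}\label{le:top}
The cell $\lambda'$ contains an admissible $h$ such that no $\sigma_s^{-1}h$ with $s\in J'$ is admissible.
\end{lemma}

\begin{proof}
Fix an admissible $g\in\lambda'$. It suffices to bound the length of those $\beta\in B^+_{J'}$ for which $\beta^{-1}g$ is admissible.

For $a\in I_{J'}$, the complex $N=g^{-1}\beta L_a$ is non--zero and has no cohomology at $o$. Let $-j$ be the lowest degree of its cohomology. Since $o$ is joined to every vertex, $\Ext^1(L_o,H^{-j}N)\ne0$. This group embeds in
\[
\Hom(L_o,N[1-j])=\Hom(X_{\beta^{-1}g},L_a[1-j]),
\]
so $j\le k+1$. Hence the cohomological degrees of $\beta L_a=gN$ are bounded below, uniformly in $\beta$.

On the other hand, let $r$ be the number of factors in the Garside normal form of the image of $\beta$ in the Artin monoid of the Dynkin graph $I_{J'}$. By \cite[Prop.~3.1]{BT} and Calabi--Yau duality, $\Hom(L_{a'},\beta L_a[-r])\ne0$ for some $a,a'\in I_{J'}$. So $r$ is bounded, and with it the length of $\beta$.
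\end{proof}

\begin{lemma}\label{le:persist}
Let $J'\subset J$ be spherical, and let $M$ be a module such that
\begin{enumerate}
\item[(a)] $d(M)^{J'}$ is orthogonal to $V_J$,
\item[(b)] $0$ is an interior point of $\cP_{J'}(M)\subset V_{J'}$,
\item[(c)] $\Hom(M,\cF_s)\ne0$ for every $s\in J'$.
\end{enumerate}
Let $X\in\cD^{\le k}$ with $H^kX=M$, and let $\beta\in B_J^+$ be such that $\beta^{-1}X\in\cD^{\le k}$. Then, for every submodule $K\subset M$ in $\cH_{J'}$, the object $\beta^{-1}(M/K)$ is a module, and the natural map $H^k(\beta^{-1}X)\to\beta^{-1}(M/K)$ is surjective.
\end{lemma}

\begin{proof}
Throughout, $K$ denotes a submodule of $M$ in $\cH_{J'}$. We first show that, for $w\in W_J$,
\begin{equation}\label{eq:HomK}
\Hom(M,\cF_w)=0\quad\Longrightarrow\quad\Hom(K,\cF_w)=0 .
\end{equation}
If the conclusion fails, $\cF_w$ contains some $L_a$ with $a\in I_s$ and $s\in J'$. Then $w^{-1}\gamma_s$ is negative, so $w$ has a reduced word beginning with $s$. Hence $\cF_s\subset\cF_w$, which contradicts (c).

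We now argue by induction on the length of $\beta$. Suppose first that $\beta=\sigma_w$. The fibre of $X\to(M/K)[-k]$ lies in $\cD^{\le k}$, and its $H^k$ is $K$. By \eqref{eq:HomK} and Lemma \ref{le:tilt}(2), its image under $\Theta_w^{-1}$ lies in $\cD^{\le k}$, and $\Theta_w^{-1}(M/K)$ is a module. The claim follows.

Otherwise, $\beta=\sigma_w\sigma_s\beta'$ with $\beta'$ positive, $w=us$ and $\ell(w)>\ell(u)$. For $a\in I_s$, set $N_a=\Theta_uL_a$. This is a module in $\cF_w$, and $\Theta_s^{-1}\Theta_w^{-1}N_a=L_a[-2]$. Since $\Theta_s^{-1}\Theta_w^{-1}X\in\cD^{\le k}$, we get
\begin{equation}\label{eq:vanish}
\Hom(X,N_a[j])=0\qquad(j\le1-k).
\end{equation}
In particular, $\Hom(M,N_a)=\Ext^1(M,N_a)=0$. Also $\Hom(K,N_a)=0$ by \eqref{eq:HomK}. The groups $\Hom(M/K,N_a)$ and $\Ext^1(M/K,N_a)$ therefore vanish, and
\[
(d(M/K),u\gamma_s)=\sum_{a\in I_s}\omega_a\,\chi(M/K,N_a)=\sum_{a\in I_s}\omega_a\dim\Hom(N_a,M/K)\ge0 .
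\]
By (a), the linear form $(\cdot,u\gamma_s)$ is non--negative on $\cP_{J'}(M)$. By (b), it vanishes there. Hence $\Hom^\bullet(N_a,M/K)=0$ for all $a$ and $K$.

Let $\zeta=\sigma_u\sigma_s\sigma_u^{-1}$, so that $\beta=\zeta\sigma_w\beta'$. By \eqref{eq:twist}, there is a natural triangle
\[
\bigoplus_{a\in I_s}\Hom^\bullet(N_a,Y)\otimes N_a\to Y\to\zeta^{-1}Y .
\]
For $Y=M/K$, the first term is zero. For $Y=X$, it lies in $\cD^{\le k}$ by \eqref{eq:vanish} and duality, and it maps to zero in $H^kX=M$ because $\Hom(N_a,M)=0$. Thus $\zeta^{-1}X\in\cD^{\le k}$ and $H^k(\zeta^{-1}X)=M$, compatibly with the maps to $M/K$. We conclude by applying the induction hypothesis to $\zeta^{-1}X$ and $\sigma_w\beta'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:plateau}]
Suppose that $\lambda$ has a descent $(h_1,s_1)$ and that $\lambda'$ has none. If $d(h)_s=p_s$ for some admissible $h\in\lambda'$ and $s\in J'$, we may replace $\lambda'$ by $B_{J'\setminus s}\,h$. We can therefore assume that $d(h)_s>p_s$ for all such $h$ and $s$.

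Choose $h\in\lambda'$ as in Lemma \ref{le:top}. By \eqref{eq:psi} applied to $\lambda'$, the support function of $\cP_{J'}(M_h)$ is positive away from the origin. So $M_h$ satisfies (a), (b) and (c).

By Lemma \ref{le:above}, there is an admissible $h_0$ with $h_1\in B_J^+h_0$ and $h=\beta h_0$ for some $\beta\in B_J^+$. By Lemma \ref{le:up}, $h_0$ is unstable. But Lemma \ref{le:persist} shows that each $\beta^{-1}(M_h/K)$ is a quotient of $M_{h_0}$, necessarily by a submodule in $\cH_J$. Hence $\cP_J(M_{h_0})$ contains the image of $\cP_{J'}(M_h)$ under an element of $W_J$. It therefore contains $0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{pr:peak}}

It suffices to treat a path $\mu,\lambda_1,\dots,\lambda_r,\nu$ in which the $\lambda_j$ have height $c$, while $\mu$ and $\nu$ are lower. The $\lambda_j$ share the same vector $p$. Let $J_j$ be the type of $\lambda_j$.

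Assume first that $(p,\gamma_s)\le0$ for all $s\in S$. Then $\mu$ is the cell of a descent of $\lambda_1$, and $\nu$ is the cell of a descent of $\lambda_r$. Let $\lambda'\subset\lambda$ be two consecutive cells among the $\lambda_j$. A descent $(h,s)$ of $\lambda'$ is also a descent of $\lambda$, and its two cells are adjacent. Together with Proposition \ref{pr:plateau}, this shows that every $\lambda_j$ has a descent. By Proposition \ref{pr:descent}, the cells of all these descents lie in one component of $\cX_k^{<c}$.

Assume now that $(p,\gamma_s)>0$ for some $s$. Let $Z=\{s\in S\mid(p,\gamma_s)\ge0\}$. Let $R$ be the union of those connected components of the Coxeter graph on $Z$ which contain an $s$ with $(p,\gamma_s)>0$. On each such component, $p$ is strictly positive. The Gram matrix of the component sends the restriction of $p$ to a non--negative, non--zero vector, and is therefore positive definite. So $R$ is spherical.

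Each $J_j$ lies in $Z$, so $J_j\cup R$ is spherical too. Let $\lambda_j^+$ be the cell of this type which contains $\lambda_j$. Its height is less than $c$, and consecutive cells $\lambda_j^+$ are nested. Moreover, $\mu\subset\lambda_1^+$. Indeed, either $\mu\subset\lambda_1$, or $\mu$ has type $J_1\cup\{s\}$ with $(p,\gamma_s)>0$. Similarly, $\nu\subset\lambda_r^+$. Lemma \ref{le:chain} now joins $\mu$ to $\nu$ in $\cX_k^{<c}$. This proves Proposition \ref{pr:peak}.\qed

\section{The extended crystal}\label{se:crystal}

In this section, we record the cohomology of a twisted simple module by a sequence of crystal elements.

\subsection{}

Let $\g$ be a symmetrisable Kac--Moody algebra, with simple roots $\alpha_i$ indexed by $S$. By \cite[14.1.2]{L1}, its Cartan datum is obtained by folding a graph $I$ along an automorphism whose orbits $I_i$ contain no edges. With $\omega_a=|I_i|^{-1/2}$ for $a\in I_i$, this is an unfolding of the Weyl group $W$. Extend the automorphism by fixing $o$, and put $I_o=\{o\}$. Folding the extended graph gives a Kac--Moody algebra $\g^+\supset\g$ with index set $S^+=S\sqcup\{o\}$.

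Let $\cB$ be the crystal $B(\infty)$ of $\g^+$, with highest element $1$. Denote its two families of operators by $\tilde e_i,\tilde f_i,\ve_i$ and $\tilde e_i^*,\tilde f_i^*,\ve_i^*$. Let
\[
\cS_i:\{b\mid\ve_i(b)=0\}\to\{b\mid\ve_i^*(b)=0\}
\]
be Saito's bijection \cite{Sa}.

Let $\widehat\cB$ be the set of sequences $\bb=(b_l)_{l\in\Z}$ in $\cB$ with $b_l=1$ for almost all $l$. Write $|\bb|$ for the sum of the heights of the weights of the $b_l$. For $i\in S$, define a bijection $\sR_i$ of $\widehat\cB$ by
\begin{equation}\label{eq:R}
(\sR_i\bb)_l=(\tilde f_i^*)^{\ve_i(b_{l+1})}\,\cS_i\big(\tilde e_i^{\,\ve_i(b_l)}b_l\big).
\end{equation}
For a word $g$ in the $\sigma_i^{\pm1}$, let $\sR_g$ be the corresponding composition. For $j\in S^+$, let $\bb^j$ be the sequence whose only non--trivial entry is $\tilde f_j1$, in position $0$. Set $Y_j=\bigoplus_{a\in I_j}L_a$.

\begin{prop}\label{pr:crystal}
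Let $\bb=\sR_g\bb^j$. If $b_l$ has weight $-\sum n_i\alpha_i$, then $H^l(gY_j)$ has dimension $n_i$ at each vertex of $I_i$. If the graph automorphism is trivial, $b_l$ is the component of the nilpotent variety in which $H^l(gY_j)$ has a dense orbit.
\end{prop}

\begin{proof}
The crystal $\cB$ is the set of fixed points of the automorphism in the crystal of the extended graph. Under this identification, $\tilde f_i=\prod_{a\in I_i}\tilde f_a$, and likewise for the starred operators (\cite[\S14.4]{L1}, \cite{NS}). Thus $\sR_i$ is the restriction of $\prod_{a\in I_i}\sR_a$, and we may work in the unfolded crystal.

Its elements are the irreducible components of the varieties of nilpotent $\Pi$--modules \cite{KS}. Let $M$ be a general module in a component $b$, and let $\soc_aM$ be the $L_a$--isotypic part of its socle. Then $\ve_a(b)=\dim\soc_aM$, and $M/\soc_aM$ is general in $\tilde e_a^{\,\ve_a(b)}b$. The starred operators are described dually, using the top of $M$. If $\ve_a(b)=0$, then $\Theta_aM$ is a general module in $\cS_ab$ (\cite[Thm.~5.3]{BK}, \cite[\S5]{BKT}). A module with $\Ext^1(M,M)=0$ has an open orbit, so it is general in a unique component.

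Let $X\in\cD$ satisfy $\Hom(X,X[1])=0$, as $Y_j$ and all its twists do. As in \cite{IU}, consider the spectral sequence
\[
E_2^{m,n}=\bigoplus_l\Ext^m(H^lX,H^{l+n}X)\Longrightarrow\Hom(X,X[m+n]).
\]
It is concentrated in the columns $m=0,1,2$, so the middle column survives. Hence $\Ext^1(H^lX,H^lX)=0$ for all $l$, and $X$ defines a sequence of components $\bb(X)$.

For any module $M$, the module $H^0\Theta_aM=\Theta_a(M/\soc_aM)$ has no quotient $L_a$, and $H^{-1}\Theta_aM=\soc_aM$. The truncation triangles of $X$ therefore give exact sequences
\[
0\to\Theta_a(H^lX/\soc_aH^lX)\to H^l(\Theta_aX)\to\soc_aH^{l+1}X\to0,
\]
in which the last term is the $L_a$--isotypic top of the middle one. Comparing with \eqref{eq:R}, we get $\bb(\Theta_aX)=\sR_a\bb(X)$. The proposition follows by induction on the length of the word $g$.
\end{proof}

\section{Leading terms of Lusztig's automorphisms}\label{se:leading}

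In this section, we lift the operators $\sR_i$ to an algebra with one copy of $U_q^-\g^+$ in each degree $l\in\Z$. We then compare its classical limit with that of $U_q\g^+$.

\subsection{The dual canonical basis}

Let $q_i=q^{(\alpha_i,\alpha_i)/2}$. Let $\A$ be the $\Q(q^{1/2})$--algebra generated by $f_i$, $i\in S^+$, subject to the quantum Serre relations, and graded by $\wt f_i=\alpha_i$. It has two embeddings $x\mapsto x^\pm$ into $U=U_q\g^+$, given by
\[
f_i^+=(q_i-q_i^{-1})E_i\qquad\text{and}\qquad f_i^-=(q_i^{-1}-q_i)F_i .
\]
Let $x\mapsto\bar x$ be the anti--involution of $\A$ which fixes each $f_i$ and inverts $q^{1/2}$. For homogeneous elements, set
\[
x\odot y=q^{-(\wt x,\wt y)/2}xy .
\]

Let $\{G(b)\}_{b\in\cB}$ be the dual canonical basis of $\A\cong U^-$. We rescale each element by the power of $q^{1/2}$ which makes it bar--invariant, so that $G(\tilde f_i1)=f_i$. Let $T_i$ be Lusztig's automorphism $T'_{i,-1}$ of $U$ \cite[37.1.3]{L1}. It satisfies
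\begin{equation}\label{eq:Tii}
T_i(f_i^+)=K_i^{-1}f_i^-\qquad\text{and}\qquad T_i(f_i^-)=f_i^+K_i .
\end{equation}
We use the following standard facts \cite{Ka,L1,L2,Sa,Ki}.

\begin{enumerate}
\item[(F1)] The $G(b)$ with $\ve_i(b)=0$ span a subalgebra $\A[i]$, and those with $\ve_i^*(b)=0$ span a subalgebra $\A^*[i]$. Define $\Lambda_i:\A[i]\to\A^*[i]$ by $\Lambda_iG(b)=G(\cS_ib)$. For homogeneous $x\in\A[i]$, the element $T_i(x^\pm)$ equals $\Lambda_i(x)^\pm$ times a power of $q^{1/2}$.
\item[(F2)] If $\ve_i(b)=0$, then
\[
f_i^n\odot G(b)\in G(\tilde f_i^nb)+\sum_{\ve_i(b')<n}q^{1/2}\Z[q^{1/2}]\,G(b').
\]
The same holds for $G(b)\odot f_i^n$, with $\ve_i^*$ and $\tilde f_i^*$ in place of $\ve_i$ and $\tilde f_i$.
\item[(F3)] Let $\bA$ be the localisation of $\Q[q^{1/2}]$ at $q^{1/2}=1$. The $\bA$--span $\A_\bA$ of the $G(b)$ is a subalgebra, dual to Lusztig's integral form. Its quotient $\cO$ by $q^{1/2}-1$ is a commutative domain, graded by height. Indeed, $\cO$ is the graded dual of a connected cocommutative Hopf algebra over $\Q$.
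\end{enumerate}

\subsection{The bosonic extension}

Let $\widehat\A$ be the algebra generated by elements $f_{i,l}$, for $i\in S^+$ and $l\in\Z$. The relations are the quantum Serre relations for each fixed $l$, together with
\begin{equation}\label{eq:boson}
f_{i,l}f_{j,m}=q^{(-1)^{m-l}(\alpha_i,\alpha_j)}f_{j,m}f_{i,l}+\delta_{ij}\delta_{m,l+1}(1-q_i^{-2})\qquad(l<m).
\end{equation}
Write $x\mapsto x_l$ for the homomorphism $\A\to\widehat\A$ given by $f_i\mapsto f_{i,l}$. Set $\wt f_{i,l}=(-1)^l\alpha_i$, and define $\odot$ and the bar anti--involution on $\widehat\A$ as before. The following is proved in \cite{KKOP1,KKOP2}, for any symmetrisable Cartan matrix. The index $l$ is the negative of the one used there.

\begin{theorem}[Kashiwara--Kim--Oh--Park]\label{th:KKOP}\hfill
\begin{enumerate}
\item The ordered products $P(\bb)=\cdots\odot G(b_l)_l\odot G(b_{l+1})_{l+1}\odot\cdots$, for $\bb\in\widehat\cB$, form a basis of $\widehat\A$.
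\item For each $i$, there is an algebra automorphism $\widehat T_i$ of $\widehat\A$ such that
\[
\widehat T_i(f_{i,l})=f_{i,l-1}\qquad\text{and}\qquad\widehat T_i(x_l)=\Lambda_i(x)_l\quad(x\in\A[i]).
\]
\end{enumerate}
\end{theorem}

These authors also show that $\widehat T_i$ permutes a global basis. We need this property together with a degree estimate, so we give the short argument.

\begin{lemma}\label{le:boson}
Let $g$ be a word in the $\sigma_i^{\pm1}$, and let $\bb=\sR_g\bb^j$. Then
\[
\widehat T_g(f_{j,0})\in P(\bb)+\sum_{|\bb'|<|\bb|}\Z[q^{1/2}]\,P(\bb').
\]
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the $\Z[q^{1/2}]$--span of the $P(\bb')$. The automorphism $\widehat T_i$ acts on weights by the reflection $s_i$, so it preserves $\odot$. For $n_l\ge0$ and $\ve_i(b_l')=0$, it therefore maps
\begin{equation}\label{eq:shift}
\bigodot_l\big(f_{i,l}^{\,n_l}\odot G(b'_l)_l\big)\quad\text{to}\quad\bigodot_l\big(G(\cS_ib'_l)_l\odot f_{i,l}^{\,n_{l+1}}\big),
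\end{equation}
and no factors need to be reordered. By (F2), each of these two families is a basis of $\mathcal L$. Thus $\widehat T_i\mathcal L=\mathcal L$, and $\widehat T_iP(\bb')\equiv P(\sR_i\bb')$ modulo $q^{1/2}\mathcal L$. It follows that $x=\widehat T_g(f_{j,0})$ lies in $P(\bb)+q^{1/2}\mathcal L$.

Each $\widehat T_i$ maps the generators to bar--invariant elements, so it commutes with the bar map. Hence $\bar x=x$. By \eqref{eq:boson}, $\overline{P(\bb')}-P(\bb')$ is a combination of $P(\bb'')$ with $|\bb''|<|\bb'|$. So the coefficients in $x$ of the terms $P(\bb')$ with $|\bb'|$ maximal are bar--invariant. A bar--invariant element of $\Z[q^{1/2}]$ is constant. Therefore $P(\bb)$ is the only such term, and its coefficient is $1$.
\end{proof}

\subsection{The classical limit}

Let $\cO[i]$ and $\cO^*[i]$ be the specialisations of $\A[i]$ and $\A^*[i]$. By (F2),
\[
\cO=\Q[f_i]\otimes\cO[i]=\cO^*[i]\otimes\Q[f_i].
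\]
By (F1), $\Lambda_i$ specialises to a ring isomorphism $\cO[i]\to\cO^*[i]$. So there is a ring automorphism $\sT_i$ of $\cO\otimes\cO$ which exchanges $f_i\otimes1$ with $1\otimes f_i$, and acts by $\Lambda_i\otimes\Lambda_i$ on $\cO[i]\otimes\cO[i]$.

Let $U_\bA\subset U$ be the $\bA$--span of the elements $y^-Kx^+$, where $x,y\in\A_\bA$ and $K$ is a monomial in the $K_i^{\pm1}$. By the triangular decomposition, there is a linear map
\[
\pi:U_\bA\to\cO\otimes\cO,\qquad y^-Kx^+\mapsto y\otimes x ,
\]
which sets $q^{1/2}$ equal to $1$.

\begin{lemma}\label{le:pi}
The automorphisms $T_i^{\pm1}$ preserve $U_\bA$, and $\pi\circ T_i=\sT_i\circ\pi$.
\end{lemma}

\begin{proof}
By \cite[3.1.6]{L1}, $[E_i,y^-]$ is expressed through $K_i^{\pm1}$ and the operators adjoint to left and right multiplication by $F_i$. These operators preserve $\A_\bA$, by (F3). Hence $[f_i^+,y^-]\in(q^{1/2}-1)U_\bA$ for $y\in\A_\bA$. It follows that $f_i^+U_\bA\subset U_\bA$, and that
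\begin{equation}\label{eq:leftmult}
\pi(f_i^+u)=(1\otimes f_i)\,\pi(u)\qquad(u\in U_\bA).
\end{equation}

By (F2), $U_\bA$ is spanned by the elements $(f_i^my)^-K(f_i^nx)^+$ with $x,y$ dual canonical basis elements in $\A[i]$. By \eqref{eq:Tii} and (F1), $T_i$ maps such an element to a power of $q^{1/2}$ times
\[
(f_i^+)^m\,\big(\Lambda_i(y)f_i^n\big)^-\,K'\,\Lambda_i(x)^+
\]
for some monomial $K'$. This lies in $U_\bA$. By \eqref{eq:leftmult}, its image under $\pi$ is $\Lambda_i(y)f_i^n\otimes f_i^m\Lambda_i(x)$, as required. The same computation with $\A^*[i]$ shows that $T_i^{-1}$ preserves $U_\bA$.
\end{proof}

\begin{theorem}\label{th:leading}
Let $g\in B_W$ and $j\in S^+$. Represent $g$ by a word, and let $\bb=\sR_g\bb^j$. Then
\[
\pi\big(T_g(f_j^+)\big)=\prod_{l\text{ odd}}G(b_l)\ \otimes\prod_{l\text{ even}}G(b_l)\ +\ \text{terms of degree less than }|\bb| .
\]
In particular, this element is non--zero and has degree exactly $|\bb|$.
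\end{theorem}

\begin{proof}
Define a linear map $\phi:\mathcal L\to\cO\otimes\cO$ by setting $q^{1/2}=1$ and sending $P(\bb')$ to $\prod_{l\text{ odd}}G(b'_l)\otimes\prod_{l\text{ even}}G(b'_l)$. Since $\cO$ is commutative, \eqref{eq:shift} shows that $\phi\circ\widehat T_i=\sT_i\circ\phi$. Together with Lemma \ref{le:pi}, this gives
\[
\pi\big(T_g(f_j^+)\big)=\sT_g(1\otimes f_j)=\phi\big(\widehat T_g(f_{j,0})\big).
\]
The formula now follows from Lemma \ref{le:boson}. Its first term is non--zero because $\cO\otimes\cO$ is a domain.
\end{proof}

\section{Faithfulness and its consequences}

\subsection{The quantum Weyl group}

The group $B_W$ acts on integrable $U_q\g$--modules by Lusztig's operators, which we also denote by $T_g$. On an integrable $U$--module, they satisfy $T_g(uv)=T_g(u)T_g(v)$ \cite[Ch.~37 and 39]{L1}. The following statement is slightly stronger than faithfulness.

\begin{theorem}\label{th:faithful}
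Let $g\in B_W$. Suppose that, on every integrable highest weight $U_q\g$--module, $T_g$ multiplies the vectors of weight $\mu$ by a scalar which depends only on the integers $\mu(h_i)$, $i\in S$. Then $g=1$.
\end{theorem}

\begin{proof}
An integrable highest weight $U$--module is a direct sum of such modules over $U_q\g$. So $u=T_g(f_o^+)$ acts on its vectors of weight $\mu$ as $\eta(\mu)f_o^+$, for a scalar $\eta(\mu)$ independent of the module. We claim that $u\in U^0f_o^+$.

Write $u=\sum y\,x\,k_{y,x}$, where $k_{y,x}\in U^0$ and $y,x$ run over homogeneous bases of $U^-$ and $U^+$ containing $1$ and $f_o^+$. Let $\mu$ be sufficiently dominant, and consider
\[
u_\mu=\sum k_{y,x}(\mu)\,yx-\eta(\mu)f_o^+ .
\]
Suppose that $u_\mu\ne0$, and let $\nu$ be minimal among the weights of the $x$ which occur in it. On the $\mu$--weight space of the irreducible module of highest weight $\mu+\nu$, only the terms with $x$ of weight $\nu$ act. This module agrees with the Verma module in all the weights involved, so these terms act by a non--zero operator. This is a contradiction. Thus $k_{y,x}(\mu)=0$ for all sufficiently dominant $\mu$, unless $(y,x)=(1,f_o^+)$. The claim follows.

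Consequently, $\pi(u)$ has degree one. By Theorem \ref{th:leading}, $|\sR_g\bb^o|=1$. The complex $gL_o$ has a composition factor $L_o$ in degree $0$, so Proposition \ref{pr:crystal} forces $gL_o\cong L_o$. By Theorem \ref{th:detect}, $g=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
Part (1) is a special case of Theorem \ref{th:faithful}. The other usual normalisations of the quantum Weyl group operators differ from $T_i^{\pm1}$ by a function of the weight. Since $\sigma_i\mapsto\sigma_i^{-1}$ is an automorphism of $B_W$, Theorem \ref{th:faithful} covers these as well. By the main theorem of \cite{ATL}, the monodromy of the Casimir connection on an integrable module in category $\cO$ is equivalent to the quantum Weyl group action on its quantum deformation. This gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{th:B}}\label{ss:pure}

Choose an unfolding of $W$. By Theorem \ref{th:detect}, $P_W$ embeds in $P_{\widetilde W}$. We may therefore assume that $W$ is the Weyl group of a symmetric Kac--Moody algebra.

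Let $M_\mu$ be a weight space of the $\bA$--form of an integrable highest weight module. It is a free $\bA$--module of finite rank on which $P_W$ acts. At $q^{1/2}=1$, the operator $T_i^2$ acts on it by $(-1)^{\mu(h_i)}$. The group $P_W$ is normally generated by the $\sigma_i^2$. So, at $q^{1/2}=1$, it acts on $M_\mu$ through a character $\epsilon_\mu$ with values $\pm1$, which depends only on the $\mu(h_i)$. We obtain homomorphisms
\[
P_W\to1+(q^{1/2}-1)\End_\bA(M_\mu),\qquad g\mapsto\epsilon_\mu(g)\,T_g .
\]
The target is residually torsion--free nilpotent, as one sees from its congruence quotients. By Theorem \ref{th:faithful}, the kernels of these homomorphisms have trivial intersection. Hence $P_W$ is residually torsion--free nilpotent.\qed

\subsection{Proof of Theorem \ref{th:C}}\label{ss:loop}

Let $\g$ be the untwisted affine algebra of $\dot\g$. A finite--dimensional representation of $U_\hbar(L\dot\g)$ means one which is free of finite rank over $\C[\![\hbar]\!]$.

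These representations separate the elements of $U_\hbar(L\dot\g)$. Indeed, take a fundamental representation \cite{CP}, together with all its twists by shifts of the spectral parameter. The common kernel of their classical limits is a proper graded ideal of $L\dot\g$, and so is zero. Tensor products of these limits therefore separate the elements of $U(L\dot\g)$. The assertion follows because $U_\hbar(L\dot\g)$ is a flat deformation of $U(L\dot\g)$.

Suppose now that $g\in B_W$ acts trivially on all finite--dimensional representations. Then $T_g(f_j^+)=f_j^+$ in the quantum loop algebra, for every $j\in S$. This algebra is obtained by setting a central monomial in the $K_i$ equal to $1$. The map $\pi$ sets all the $K_i$ equal to $1$, so $\pi(T_gf_j^+)=1\otimes f_j$.

By Theorem \ref{th:leading} and Proposition \ref{pr:crystal}, $gY_j$ is a shift of $Y_j$. Thus $g$ permutes the modules $L_a$ with $a\in I_j$, up to shift. By \eqref{eq:twist}, $g\sigma_jg^{-1}$ and $\sigma_j$ then act in the same way on isomorphism classes of objects. Theorem \ref{th:detect} implies that $g$ commutes with every $\sigma_j$. An irreducible Artin group of affine type has trivial centre \cite{MS}, so $g=1$. This proves (1).

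Every irreducible affine Coxeter group is the Weyl group of an untwisted affine algebra. By (1), its Artin group is separated by homomorphisms to the groups $GL_n(\C[\![\hbar]\!])$. The image of each of these is a finitely generated linear group, and so is residually finite by Malcev's theorem. A general Artin group of affine type is a direct product of irreducible ones, and (2) follows.\qed

\end{document}
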